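\documentclass{amsart}
\usepackage{amssymb}

\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\asdim}{asdim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bd}{\partial}
\numberwithin{equation}{section}

\begin{document}

\title{Asymptotic dimension of groups of type $FP_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group of type $FP_\infty$ with finite decomposition complexity has finite asymptotic dimension. The proof also shows that Thompson's group $F$ has neither finite decomposition complexity nor asymptotic property C, and that property A does not imply asymptotic property C for graphs of bounded degree.
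\end{abstract}

\maketitle

\section{Introduction}

Gromov's asymptotic dimension \cite{Gro} became a central invariant of groups when Yu \cite{Yu} showed that its finiteness implies the Novikov conjecture for groups with a finite classifying space. Finiteness has since been relaxed in two ways. One is Dranishnikov's asymptotic property C \cite{Dr1}. The other is the finite decomposition complexity (FDC) of Guentner, Tessera and Yu, which implies the stable Borel conjecture \cite{GTY1}. Both are special cases of straight finite decomposition complexity (sFDC), see \cite{DZ}:
\[
\asdim<\infty\ \Longrightarrow\
\left\{\begin{array}{c}\text{FDC}\\ \text{asymptotic property C}\end{array}\right\}
\ \Longrightarrow\ \text{sFDC}\ \Longrightarrow\ \text{property A}.
\]

Finiteness conditions on a group have a strong effect at the bottom of this hierarchy. Gentimis \cite{Gen}, and independently Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}, proved that asymptotic dimension one forces a finitely presented group to be virtually free (see also \cite{FW}). We show that they also have a strong effect on its infinite-dimensional part.

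\begin{thm1}
Let $G$ be a group of type $FP_\infty$ with sFDC. Then there is a number which bounds the asymptotic dimension of every subset of $G$ of finite asymptotic dimension.
\end{thm1}

From the proof we obtain our main application.

\begin{thm2}
A group of type $FP_\infty$ has FDC if and only if it has finite asymptotic dimension.
\end{thm2}

Nothing is assumed about torsion or cohomological dimension. The class of countable groups with FDC contains the linear, the elementary amenable and the hyperbolic ones, and it is closed under subgroups, extensions, amalgams and direct unions \cite{GTY1,GTY2}. Theorem 2 is a large scale counterpart of Kropholler's theorem \cite{Kr} that a torsion-free hierarchically decomposable group of type $FP_\infty$ has finite cohomological dimension.

\begin{corollary}
Thompson's group $F$ does not have sFDC. Hence no finitely generated group containing $F$, for instance $T$ or $V$, has FDC or asymptotic property C.
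\end{corollary}

Wu and Chen \cite{WC} had ruled out FDC for the word metric of an infinite generating set of $F$. The corollary concerns the usual word metric. At the end of the paper we use the same method to show that the last implication above cannot be reversed.

\begin{thm3}
There is a connected graph of degree at most $9$ which has property A but does not have sFDC. In particular it does not have asymptotic property C.
\end{thm3}

The recent preprint \cite{Gri} shows that the first Grigorchuk group does not have FDC, so property A does not imply FDC. For sFDC and for asymptotic property C we know of no earlier example of bounded geometry. We do not know whether the graph in Theorem 3 can be a Cayley graph, nor whether FDC can be replaced by sFDC in Theorem 2.

The argument of \cite{Gen} uses van Kampen diagrams to see that a cover of multiplicity two at the scale of the relators constrains loops of every length. Lemma 2 below is a version of this which can be iterated in all dimensions. We use chain maps between Rips complexes as in \cite{KK}, and the conclusion of Lemma 3 is a form of the finite coarse cohomological dimension of \cite{Mar}. The obstruction theory with bounded cochains in Lemma 4 is Dranishnikov's \cite[\S3]{Dr2}. We supply the bounded cochains by rounding, as one does when comparing real and integral bounded cohomology.

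\section{Preliminaries}

\textbf{Metric Spaces}. Distances are allowed to be infinite. A \textit{graph} is simplicial and of bounded degree, but not necessarily connected. We identify it with its vertex set, equipped with the path metric. The closed $s$-neighbourhood of $A$ is $N_s(A)$, and $\|\cdot\|$ is the $\ell^1$-norm.

A \textit{partition} of $Y$ is a surjection $\pi:Y\to V$, and its \textit{parts} are the fibres. It has \textit{$r$-multiplicity} at most $m$ if no set of diameter at most $r$ meets more than $m$ parts.

Suppose that $\pi$ has $3L$-multiplicity at most $m+1$. Let $p(y)$ be the probability measure on $V$ proportional to $v\mapsto\max\{0,L-d(y,\pi^{-1}(v))\}$. We call $p$ the \textit{$L$-smoothing} of $\pi$. The measure $p(y)$ is supported in $\pi(N_L(y))$. Before normalization it has mass at least $L$, and each coordinate is $1$-Lipschitz in $y$. Therefore
\begin{equation}\label{smooth}
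\|p(y)-p(y')\|\le \frac{2(m+1)}{L}\,d(y,y')\qquad\text{whenever } d(y,y')\le L .
\end{equation}

\medskip

\textbf{Asymptotic Dimension}. A family $\cY$ of metric spaces is \textit{bounded} if the diameters of its members have a common finite bound. We write $\asdim\cY\le m$ if for every $r$ there is $D$ such that each $Y\in\cY$ has a partition of $r$-multiplicity at most $m+1$ into parts of diameter at most $D$. For one space this is Gromov's definition. It is a coarse invariant, and $\asdim\Z^d=d$ \cite{BD}.

We say that $\cY$ \textit{$R$-decomposes} over $\cZ$ if every $Y\in\cY$ is a union $Y_0\cup Y_1$, where each $Y_i$ is a union of members of $\cZ$ at mutual distances greater than $R$.

\begin{definition}
The families with \textit{FDC} form the smallest class that contains the bounded families, and that contains $\cY$ whenever, for every $R$, $\cY$ $R$-decomposes over some family of the class. A space $X$ has FDC if $\{X\}$ does.

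A space $X$ has \textit{sFDC} if for every sequence $R_1<R_2<\cdots$ there are families $\cY_0=\{X\},\cY_1,\dots,\cY_\ell$ such that $\cY_{i-1}$ $R_i$-decomposes over $\cY_i$ and $\cY_\ell$ is bounded.

It has \textit{asymptotic property C} if for every such sequence it is covered by finitely many bounded families $\mathcal U_1,\dots,\mathcal U_\ell$, where distinct members of $\mathcal U_i$ are more than $R_i$ apart.
\end{definition}

All three properties are coarse invariants and pass to subspaces. In the definition of sFDC we can remove overlaps one step at a time. We then get partitions $\pi_0,\dots,\pi_\ell$ of $X$ such that $\pi_0$ is constant, the parts of $\pi_\ell$ form a bounded family, and
\begin{equation}\label{nested}
\pi_i \text{ refines } \pi_{i-1} \text{ and has $R_i$-multiplicity at most $2$ on each part of } \pi_{i-1}.
\end{equation}

A graph $X$ has \textit{property A} if for all $r,\varepsilon>0$ there are $s$ and probability measures $\mu_x$ supported in $N_s(x)$, for $x\in X$, such that $\|\mu_x-\mu_y\|<\varepsilon$ whenever $d(x,y)\le r$ \cite{HR}.

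\medskip

\textbf{Chains}. We write $\Delta(V)$ for the complex of all finite nonempty subsets of $V$. The Rips complex $P_r(X)\subset\Delta(X)$ consists of those of diameter at most $r$. It is finite-dimensional when $X$ is a graph. Points of a complex are regarded as probability measures on its vertices, with the $\ell^1$-metric. Chains are oriented simplicial chains over $\Z$. A \textit{chain map} from one complex to another is an augmentation-preserving map of their chain complexes.

Let $\pi:X\to V$ be a partition, and let $f$ be a homomorphism from the chains of a subcomplex of $P_r(X)$ to the chains of $\Delta(V)$. We say that $f$ has \textit{displacement} at most $s$ if $f(\sigma)$ is a chain of $\Delta(\pi(N_s(\sigma)))$ for every simplex $\sigma$. We call $f$ \textit{controlled} if it has finite displacement and $\sup_\sigma\|f(\sigma)\|<\infty$. For maps with values in $\Delta(X)$ we take $\pi$ to be the identity.

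Norms will be bounded by the following remark. There are finitely many systems of linear equations over $\Z$ whose size and coefficients are at most $B$. So each solvable one has a solution whose norm is bounded in terms of $B$.

\begin{definition}
A partition $\pi:X\to V$ has \textit{homological dimension} at most $n$, \textit{with control function} $s$, if for every $r$ there is a controlled chain map from $P_r(X)$ to $\Delta(V)$ which has displacement at most $s(r)$ and vanishes in degrees greater than $n$.
\end{definition}

\textbf{Groups}. A group $G$ is of \textit{type $FP_\infty$} if the trivial module $\Z$ has a resolution by finitely generated projective $\Z G$-modules. Such a group is finitely generated, and we identify it with a Cayley graph. By Brown's criterion \cite{Br}, for all $k$ and $\rho$ there is $\rho'\ge\rho$ such that every reduced $k$-cycle of $P_\rho(G)$ bounds in $P_{\rho'}(G)$.

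\begin{definition}
A graph $X$ is \textit{coarsely of type $FP_\infty$} if for every $k$ there is $\rho_k$ such that, for every $r$, there is a controlled chain map from the $k$-skeleton of $P_r(X)$ to $P_{\rho_k}(X)$.
\end{definition}

The point is that $\rho_k$ does not depend on $r$.

\section{Main Theorem}

The proof rests on four lemmas. The first is standard.

\begin{lemma}
A group $G$ of type $FP_\infty$ is coarsely of type $FP_\infty$.
\end{lemma}

\begin{proof}
Put $\rho_0=1$, and let $\rho_{k+1}$ be given by Brown's criterion for $k$ and $\rho_k$. Fix $r$ and start with the identity on vertices. Suppose that a controlled chain map $\alpha$ to $P_{\rho_k}(G)$ is defined on the $k$-skeleton of $P_r(G)$. As $\sigma$ runs over the $(k+1)$-simplices, the reduced cycles $\alpha(\bd\sigma)$ have bounded norm and lie within bounded distance of $\sigma$. So they fall into finitely many $G$-orbits. Fill one cycle from each orbit in $P_{\rho_{k+1}}(G)$, using $0$ for the zero cycle. Translates of these fillings give a controlled extension of $\alpha$.
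\end{proof}

The next lemma is the key step. A decomposition at a single scale, which can be named in advance, gives information at all scales.

\begin{lemma}
Let $X$ be coarsely of type $FP_\infty$. For every $n$ and every function $s$ there are a number $R$ and a function $s'$ with the following property. Suppose that $\pi:X\to V$ has homological dimension at most $n$ with control function $s$. Suppose that $\pi':X\to V'$ refines $\pi$ and has $R$-multiplicity at most $2$ on each part of $\pi$. Then $\pi'$ has homological dimension at most $2n+1$ with control function $s'$.
\end{lemma}

\begin{proof}
Put
\[ k=2n+2,\qquad \rho=\rho_k,\qquad t=s(\rho),\qquad R=\rho+2t .\]
For each $r$ fix a controlled chain map $\alpha_r$ from the $k$-skeleton of $P_r(X)$ to $P_\rho(X)$, of displacement at most $u(r)$, say. Put $s'(r)=u(r)+t$. These choices do not depend on $\pi$ or $\pi'$.

Let $\varphi$ be a controlled chain map from $P_\rho(X)$ to $\Delta(V)$ which has displacement at most $t$ and vanishes above degree $n$. Write $\pi=\theta\pi'$ with $\theta:V'\to V$. For a simplex $\sigma$ of $P_\rho(X)$ let $A(\sigma)$ be the $n$-skeleton of $\Delta(\pi(N_t(\sigma)))$. Then $\varphi(\sigma)$ is a chain of $A(\sigma)$. Put
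\[ A'(\sigma)=\{\tau\in\Delta(\pi'(N_t(\sigma))) : \theta(\tau)\in A(\sigma)\}. \]
If $\sigma_1\subset\sigma$ then $A'(\sigma_1)\subset A'(\sigma)$. The set $N_t(\sigma)$ has diameter at most $R$, so $\theta$ is at most two-to-one on the vertices of $A'(\sigma)$. Hence
\begin{equation}\label{dim}
\dim A'(\sigma)\le 2n+1 .
\end{equation}
The map $\theta:A'(\sigma)\to A(\sigma)$ is onto on vertices. Any section $\lambda$ on vertices is simplicial, and $\lambda\theta$ is contiguous to the identity. So $\theta_*$ is surjective on the chains of these complexes and an isomorphism on their homology. Its kernel $E(\sigma)$ is therefore an exact complex.

We now lift $\varphi$ to a chain map $\varphi'$ such that $\varphi'(\sigma)$ is a chain of $A'(\sigma)$ and $\theta_*\varphi'=\varphi$. If $\sigma$ is a vertex, put $\varphi'(\sigma)=\lambda_*\varphi(\sigma)$. If $\varphi'$ is defined on the faces of $\sigma$, then
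\[ z=\varphi'(\bd\sigma)-\bd\lambda_*\varphi(\sigma) \]
is a cycle of $E(\sigma)$. Choose $w\in E(\sigma)$ of least norm with $\bd w=z$, and put $\varphi'(\sigma)=\lambda_*\varphi(\sigma)+w$. The complexes $A'(\sigma)$ have boundedly many vertices. By induction on the degree, the norms $\|\varphi'(\sigma)\|$ are bounded. So $\varphi'$ is controlled and has displacement at most $t$.

By \eqref{dim}, $\varphi'$ vanishes in degree $k$. Hence so does $\varphi'\alpha_r$. Extending $\varphi'\alpha_r$ by zero in all higher degrees thus gives a chain map on the whole of $P_r(X)$. It is controlled, has displacement at most $s'(r)$, and vanishes above degree $2n+1$.
\end{proof}

\begin{lemma}
Let $X$ be coarsely of type $FP_\infty$ and have sFDC. Then there is $n$ with the following property. For every $D$ there are $s$ and $B\ge1$ such that each subspace $Y\subset X$ admits a homomorphism $H:C_*(P_D(Y))\to C_{*+1}(\Delta(Y))$ of displacement at most $s$, with $\|H\sigma\|\le B$ for all $\sigma$, and with
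\begin{equation}\label{hom}
\bd H+H\bd=\mathrm{id}\qquad\text{in degrees greater than } n .
\end{equation}
\end{lemma}

\begin{proof}
The constant partition has homological dimension at most $n_0=0$ with control function $s_0=0$. Given $n_{i-1}$ and $s_{i-1}$, Lemma 2 provides $R_i$ and $s_i$, and we put $n_i=2n_{i-1}+1$. We may enlarge the $R_i$ so that they increase.

Apply sFDC to this sequence to get partitions $\pi_0,\dots,\pi_\ell$ as in \eqref{nested}. By induction, $\pi_i$ has homological dimension at most $n_i$ with control function $s_i$. Put $n=n_\ell$. The parts of $\pi_\ell$ form a bounded family. Choosing a point in each of them, we obtain for every $D$ a controlled chain map $\psi$ from $P_D(X)$ to $\Delta(X)$ which vanishes above degree $n$. Let its displacement be at most $t$.

Define $H\sigma$ inductively as the cone, from a vertex of $\sigma$, over the reduced cycle $\sigma-\psi\sigma-H\bd\sigma$ of $\Delta(N_t(\sigma))$. Then $H$ is controlled and $\bd H+H\bd=\mathrm{id}-\psi$. This proves the lemma for $Y=X$. For general $Y$, restrict $H$ to $P_D(Y)$ and compose with a nearest point retraction $N_t(Y)\to Y$. This preserves \eqref{hom}, does not increase norms, and gives displacement at most $2t$.
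\end{proof}

\begin{lemma}
Let $X$ and $n$ be as in Lemma 3, and let $\cY$ be a family of subspaces of $X$. If $\asdim\cY\le m$ and $m\ge n+2$, then $\asdim\cY\le m-1$.
\end{lemma}

\begin{proof}
Fix $r\ge 1$ and $Y\in\cY$. All constants below are independent of $Y$, and neighbourhoods are taken in $Y$.

\textit{Two partitions.} Let $\Lambda\ge1$ be a constant depending only on $m$, to be specified below, and choose $L_1>2m(m+1)\Lambda r$. Take a partition $\pi_1:Y\to V_1$ of $3L_1$-multiplicity at most $m+1$ with parts of diameter at most $D_1$. Let $p_1$ be its $L_1$-smoothing. Let $K$ be the complex whose simplices are the sets $\pi_1(S)$, where $S$ is nonempty of diameter at most $3L_1$. Then $\dim K\le m$ and $p_1$ maps $Y$ to $K$. By choosing a point in each part we regard $K$ as a subcomplex of $P_D(Y)$, where $D=3L_1+2D_1$.

Let $H,s,B$ be given by Lemma 3 for this $D$, and put $L=2(m+1)B(D+2s)$. Take a second partition $\pi:Y\to V$, with uniformly bounded parts and $5L$-multiplicity at most $m+1$. Let $p$ be its $L$-smoothing. We also write $\pi(y)$ for the Dirac measure at $\pi(y)$. Fix total orders on $Y$ and $V$.

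Let $\tau=\{w_0<\dots<w_m\}\subset V$. We say that a simplex $\sigma$ of $K$ is \textit{near} $\tau$ if $\tau\subset\pi(N_{2L}(\sigma))$. By the bound on the multiplicity this inclusion is then an equality. So $\sigma$ is near at most one $\tau$, and in that case $\pi(\sigma)\subset\tau$. If a face of $\sigma$ is near $\tau$, then so is $\sigma$.

\textit{A bounded cochain.} Fix $\tau$. For measures $\mu_0,\dots,\mu_m$ on $V$ put
\[ [\mu_0,\dots,\mu_m]=\det(\mu_i(w_j)). \]
Its absolute value is at most $\prod_i\|\mu_i\|$. It satisfies the cocycle identity on any $m+2$ probability measures whose supports together contain at most $m+1$ points. Indeed, if some $w_j$ lies in no support, all terms vanish. Otherwise the measures are supported in $\tau$. Then the square matrix obtained from $(\mu_i(w_j))$ by adding a column of ones is singular, and we expand along that column.

Define cochains on $P_{D+2s}(Y)$ by the following formulas, where $y_0<y_1<\cdots$:
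\begin{align*}
c(y_0,\dots,y_m)&=[\pi(y_0),\dots,\pi(y_m)],\\
\omega(y_0,\dots,y_m)&=[p(y_0),\dots,p(y_m)],\\
a(y_0,\dots,y_{m-1})&=\sum_{i=0}^{m-1}(-1)^i\,[p(y_0),\dots,p(y_i),\pi(y_i),\dots,\pi(y_{m-1})].
\end{align*}
The measures arising from any one simplex are supported on at most $m+1$ points in total. So $c$ is an integral cocycle, and the prism formula gives $c=\omega+\delta a$. Clearly $|a|\le m$. Subtracting one row from another and using \eqref{smooth}, we get $|\omega|\le 2(m+1)(D+2s)/L=1/B$.

The map $H$ takes chains of $K$ to chains of $P_{D+2s}(Y)$. Since $m-1>n$, we may use \eqref{hom} in degrees $m$ and $m-1$. On $K$ this gives
\[ \delta(cH)=c,\qquad cH=\omega H+a\bd H=\omega H+a-\delta e,\qquad\text{where } e=aH .\]
Let $e'$ be the integral cochain obtained from $e$ by rounding towards zero, and put
\[ b_\tau=cH+\delta e'=\omega H+a-\delta(e-e'). \]
The first expression shows that $b_\tau$ is integral and that $\delta b_\tau=c$. The second shows that $|b_\tau|\le 2m+1$. If $\sigma$ is not near $\tau$, then every determinant involved in $b_\tau(\sigma)$ has a zero column, so $b_\tau(\sigma)=0$.

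\textit{Lowering the dimension.} We define a map $g$ from $K$ to the $(m-1)$-skeleton of $\Delta(V)$. On the $(m-2)$-skeleton, and on simplices which are near no $\tau$, it is the linear extension of $\pi$. This is allowed, because $\pi$ takes at most $m$ values on such a simplex.

Let $\sigma$ be an $(m-1)$-simplex near $\tau$. On $\sigma$ let $g$ be a Lipschitz map to the sphere $\bd\tau$ which agrees with the linear map on $\bd\sigma$, and whose difference with the linear map has degree $-b_\tau(\sigma)$.

Let $\sigma$ be an $m$-simplex near $\tau$. Then $g$ maps $\bd\sigma$ to $\bd\tau$ with degree $c(\sigma)-b_\tau(\bd\sigma)=0$. So it extends to a Lipschitz map $\sigma\to\bd\tau$.

The orders identify $\sigma$ and $\tau$ with standard simplices. Since $|b_\tau|\le 2m+1$, the data in these two steps then range over a finite set depending only on $m$. We make the choices once and for all for each case. Then $g$ is $\Lambda$-Lipschitz on every simplex, with $\Lambda$ depending only on $m$.

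Each measure $gp_1(y)$ is supported on at most $m$ points. Let $\pi'(y)$ be a point of largest weight, so that its weight is at least $1/m$. Let $S\subset Y$ have diameter at most $r$. Then $p_1(S)$ lies in one simplex of $K$. By \eqref{smooth} and the choice of $L_1$, the set $gp_1(S)$ has diameter less than $1/m$. Hence $\pi'(S)$ lies in the support of $gp_1(y)$ for any $y\in S$, and $\pi'$ has $r$-multiplicity at most $m$. Finally $\pi'(y)\in\pi(N_{2L+D}(y))$, so the parts of $\pi'$ are uniformly bounded.
\end{proof}

\begin{thm1}
Let $G$ be a group of type $FP_\infty$ with sFDC. Then there is a number which bounds the asymptotic dimension of every subset of $G$ of finite asymptotic dimension.
\end{thm1}

\begin{proof}
By Lemma 1 we can apply Lemma 3 to $G$, and we obtain a number $n$. Repeated use of Lemma 4 shows that
\begin{equation}\label{gap}
\asdim\cY<\infty\ \Longrightarrow\ \asdim\cY\le n+1
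\end{equation}
for every family $\cY$ of subsets of $G$.
\end{proof}

\begin{remark}
The group structure was used only in Lemma 1. So \eqref{gap} holds, for some $n$, in every graph which is coarsely of type $FP_\infty$ and has sFDC.
\end{remark}

\begin{thm2}
A group of type $FP_\infty$ has FDC if and only if it has finite asymptotic dimension.
\end{thm2}

\begin{proof}
Finite asymptotic dimension implies FDC by \cite{GTY2}. Conversely, let $G$ be of type $FP_\infty$ with FDC. Then $G$ has sFDC, so \eqref{gap} holds for some $n$. For a family $\cY$ let $\cY^G$ consist of its members which are isometric to subsets of $G$. Consider the class of all $\cY$ with $\asdim\cY^G\le n+1$. It contains the bounded families.

Suppose that, for every $r$, $\cY$ $r$-decomposes over a family $\cZ_r$ of this class. Each $Y\in\cY^G$ is a union $Y_0\cup Y_1$ whose pieces belong to $\cZ_r^G$. Partition every piece into uniformly bounded parts with $r$-multiplicity at most $n+2$. Use these parts on $Y_0$ and on $Y_1\setminus Y_0$. The resulting partition of $Y$ has $r$-multiplicity at most $2(n+2)$. So $\asdim\cY^G$ is finite, and by \eqref{gap} it is at most $n+1$.

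Thus $\cY$ belongs to the class. It follows that the class contains every family with FDC, and in particular $\asdim G\le n+1$.
\end{proof}

\begin{corollary}
Thompson's group $F$ does not have sFDC. Hence no finitely generated group containing $F$ has FDC or asymptotic property C.
\end{corollary}

\begin{proof}
The group $F$ is of type $FP_\infty$ and contains $\Z^d$ for every $d$ \cite{BG}. The inclusion of a subgroup is a coarse embedding, so $F$ has subsets of asymptotic dimension $d$ for every $d$. Now apply Theorem 1.
\end{proof}

\begin{remark}
Type $FP_k$ for a finite $k$ is not enough in Theorems 1 and 2. For every $k$ there is a metabelian group of type $FP_k$ containing $\Z\wr\Z$ \cite{KM}. It has FDC, and it contains $\Z^d$ for every $d$.
\end{remark}

We finish with the example. It is assembled from copies of $\Z^d$, rebuilt so that their dimension appears very slowly as the scale grows. The following lemma carries out one step of the rebuilding.

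\begin{lemma}
For all integers $j,L\ge1$ there is $M$ with the following property. Let $\Gamma$ be a connected graph of degree less than $9^{j+1}$, and let $K$ be the $j$-skeleton of $P_1(\Gamma)$. Then there are a connected graph $\Gamma'$ of degree less than $9^j$ and a surjection $q:\Gamma'\to\Gamma$ such that:
\begin{enumerate}
\item[(a)] $q$ maps every set of diameter at most $L$ into a simplex of $K$, and in particular it is $1$-Lipschitz;
\item[(b)] $d(x,y)\le M(d(q(x),q(y))+2)$ for all $x,y\in\Gamma'$;
\item[(c)] there is a chain map $\beta$ from $K$ to $P_1(\Gamma')$ such that $\|\beta\sigma\|\le M$ and all vertices of $\beta\sigma$ lie in $q^{-1}(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Colour $\Gamma$ with $9^{2j+2}$ colours so that distinct vertices within distance $2$ have different colours. Assign to the colours points of $\R^{2j}$ such that any $2j+1$ of them are affinely independent. This defines a map $\iota:K\to\R^{2j}$ which is linear on simplices.

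Call $z,z'\in K$ \textit{close} if $\|z-z'\|<1$. The supports of close points meet, so their union has at most $2j+1$ vertices, all of different colours. Put $T=5(j+1)L$. After rescaling the chosen points we may therefore assume that
\[ |\iota(z)-\iota(z')|_\infty\ge T\|z-z'\|\qquad\text{for close } z,z'. \]
The chosen points depend only on $j$ and $L$.

Let $f(z)\in\Z^{2j}$ be the coordinatewise integer part of $\iota(z)$. Say that $z\sim z'$ if $z,z'$ are close and $f(z)=f(z')$. In that case $\|z-z'\|<1/T$, so $\sim$ is an equivalence relation. The vertices of $\Gamma'$ are its classes. Two distinct classes are adjacent if they contain close points $z,z'$ with $|f(z)-f(z')|_\infty\le1$. Such points satisfy $\|z-z'\|<2/T$.

Choose a representative of each class. Representatives of adjacent classes are within $4/T$ of each other. Since $8/T<1$, the map $f$ is injective on the set consisting of a vertex of $\Gamma'$ and its neighbours. So the degree is less than $3^{2j}$.

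Let $q$ send a class to a vertex of largest weight in its representative. This weight is at least $1/(j+1)$. Hence $q$ sends the class of any point $z$ into the support of $z$, and in particular $q$ is onto. A set of diameter at most $L$ has representatives within $4L/T<1/(j+1)$ of each other. So its image lies in the support of any one of them, which proves (a).

Subdivide $K$ barycentrically until all simplices and their images under $\iota$ have diameter less than $1$. The number of subdivisions depends only on $j$ and $L$. Points of one small simplex lie in equal or adjacent classes. So sending each vertex to its class is a simplicial map from the subdivision to $P_1(\Gamma')$. Composing with the subdivision operator gives (c).

For the same reason, the classes that meet a given closed simplex of $K$ form a set of diameter at most $M$, if $M$ is large enough. Thus $q^{-1}(v)$ lies within $M$ of the class of $v$, and the classes of adjacent vertices of $\Gamma$ are within $M$ of each other. This proves (b) and the connectedness of $\Gamma'$.
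\end{proof}

\begin{thm3}
There is a connected graph of degree at most $9$ which has property A but does not have sFDC.
\end{thm3}

\begin{proof}
Fix integers $L_j\ge j^2$. For $d\ge1$ let $\Gamma_d^d$ be $\Z^d$, with two points adjacent when their $\ell^\infty$-distance is $1$. Apply Lemma 5 with $L=L_j$ for $j=d-1,\dots,1$. We get a tower of projections
\[ X_d=\Gamma^d_1\to\Gamma^d_2\to\dots\to\Gamma^d_d=\Z^d . \]
The constant $M$ for the step $\Gamma_j^d\to\Gamma_{j+1}^d$ does not depend on $d$. The graph $X_d$ has degree at most $8$ and is quasi-isometric to $\Z^d$, so $\asdim X_d=d$. Let $X$ be the disjoint union of the $X_d$. Let $\widehat X$ be obtained from $X$ and a ray by joining one vertex of $X_d$ to the $d$-th vertex of the ray, for every $d$.

\textit{The graph $\widehat X$ has property A.} Fix $j$. The graphs $X_d$ have partitions of $L_j$-multiplicity at most $j+1$ whose parts are bounded independently of $d$. For $d>j$ take the fibres of $X_d\to\Gamma^d_{j+1}$ and use (a) and (b). For the finitely many $d\le j$ use $\asdim X_d\le j$.

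Keep these parts at distance more than $L_j$ from the ray. Cut the ray into intervals of $L_j+1$ vertices, and partition the remaining points according to the interval containing their nearest point on the ray. A set of diameter at most $L_j$ either lies in one $X_d$ or lies within $L_j$ of the ray. So we have a partition of $\widehat X$ with uniformly bounded parts and $L_j$-multiplicity at most $j+3$.

Choose a point in each part and take the $(L_j/3)$-smoothing. By \eqref{smooth} we get probability measures $\mu_x$, supported within bounded distance of $x$, with $\|\mu_x-\mu_y\|\le 6(j+3)r/L_j$ for $d(x,y)\le r\le L_j/3$. For fixed $r$ this tends to $0$ as $j\to\infty$.

\textit{The graph $X$ is coarsely of type $FP_\infty$.} Fix $k\ge 1$ and $r$, and choose $j\ge\max\{k,r\}$. For each $d$ put $i=\min\{k,d\}$ and $l=\min\{j+1,d\}$. On the $k$-skeleton of $P_r(X_d)$ we compose three chain maps.

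The first goes to $P_1(\Gamma^d_l)$. If $d>j$ it is induced by the projection, which is simplicial by (a) because $L_j\ge r$. If $d\le j$ we project to $P_r(\Z^d)$ and continue with a controlled chain map to $P_1(\Z^d)$. The latter exists by the acyclic carrier theorem: assign to $\sigma$ the contractible complex $P_1(Q)$, where $Q$ is the smallest box containing $\sigma$.

The second goes from the $k$-skeleton of $P_1(\Gamma^d_l)$ to $P_1(\Gamma^d_i)$. It is the composition of the maps $\beta$ in (c), or the identity if $i=l$. It is defined because each step that occurs has index at least $k$.

The third is induced by a section $\Gamma^d_i\to X_d$ of the projection. By (b) it takes $P_1(\Gamma^d_i)$ into $P_{\rho_k}(X_d)$, where $\rho_k$ depends only on $k$.

Consider the image of a simplex $\sigma$ under the composition. In $\Gamma^d_l$ its vertices project into the projection of $\sigma$, or into the box spanned by it. Since $l\le j+1$, (b) and (c) bound the displacement and the norms independently of $d$. So these maps together form a controlled chain map from the $k$-skeleton of $P_r(X)$ to $P_{\rho_k}(X)$.

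\textit{The graph $\widehat X$ does not have sFDC.} If it did, we could intersect all pieces of its decompositions with the $X_d$, and $X$ would have sFDC. By the remark after Theorem 1, the numbers $\asdim X_d=d$ would then be bounded, which is absurd.
\end{proof}

\end{document}
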